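\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tG}{\widetilde{G}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\disc}{disc}

\title[Three-dimensional linear group actions]
{Rationality of three-dimensional linear group actions over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

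\begin{document}

\begin{abstract}
Trepalin proved that $k(x_1,x_2,x_3)^G$ is $k$-rational for every finite
subgroup $G$ of $GL_3(k)$ when $k$ has characteristic zero.
We prove this for every field $k$, allowing modular groups and imperfect fields.
More generally, we decide when the quotient of a Severi-Brauer surface by a
finite group is rational.
The classification of the finite subgroups of $PGL_3$ is not used.
Apart from a few configurations, the action descends to a finite field, where
a theorem of Colliot-Th\'el\`ene reduces the question to Sylow subgroups.
We include a short new proof of that theorem over finite fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{seInt}

Let $k$ be a field and $G$ be a finite subgroup of $GL_n(k)$, acting on
$k(x_1,\ldots,x_n)$ by linear substitutions.
A finitely generated extension of $k$ is {\it $k$-rational} if it is purely
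transcendental. It is {\it stably $k$-rational} if it becomes $k$-rational after
adjoining indeterminates, and {\it $k$-unirational} if it embeds over $k$ into a
$k$-rational field. We use the same words for varieties.
The {\it linear Noether problem} asks whether $k(x_1,\ldots,x_n)^G$ is
$k$-rational. For the regular representation this is Noether's original
problem, and the fixed field is denoted by $k(G)$.

For $n\leq 2$ the answer is always affirmative, by L\"uroth's theorem.
For $n=4$ it can be negative: the cyclic group $C_8$ embeds into $GL_4(\bQ)$,
and $\bQ(C_8)$ is not stably $\bQ$-rational (see Lenstra \cite{Le}).
This paper treats the remaining dimension $n=3$.
Here the fixed field is rational over the function field of $\bP^2_k/G$, so the
problem concerns a surface. The two general results known so far are as follows.

\begin{theorem}[Castelnuovo, Zariski \cite{Za}]\label{thCZ}
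Let $k$ be algebraically closed and $k\subset F\subset k(x,y)$ be a subfield
over which $k(x,y)$ is finite and separable. Then $F$ is $k$-rational.
\end{theorem}

\begin{theorem}[{Trepalin \cite[Theorem 1.3]{Tr1}, \cite{Tr2}}]\label{thTr}
Let $k$ be a field of characteristic zero, $S$ be a Severi-Brauer surface over
$k$ and $G\leq\Aut_k(S)$ be a finite group.
If $S\simeq\bP^2_k$ or $3$ divides $|G|$, then $S/G$ is $k$-rational.
Otherwise $S/G$ is $k$-birational to $S$.
\end{theorem}

Over non-closed fields of positive characteristic, rationality was known for
special classes of groups. These include triangular groups (Miyata \cite{Miy}),
monomial groups (Hajja \cite{Ha}), cyclic groups (Ahmad, Hajja and Kang
\cite{AHK}) and irreducible reflection groups (Kemper and Malle \cite{KM}).
To our knowledge the general case has remained open. Our main theorem settles it.

\begin{theorem}\label{thmain}
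Let $k$ be any field.\\
{\rm (1)} For every finite subgroup $G$ of $PGL_3(k)$, the quotient $\bP^2_k/G$
is $k$-rational.\\
{\rm (2)} Let $S\not\simeq\bP^2_k$ be a Severi-Brauer surface over $k$ and
$G\leq\Aut_k(S)$ be a finite group.
If $3$ divides $|G|$, then $S/G$ is $k$-rational.
If $3$ does not divide $|G|$, then $S/G$ is not $k$-unirational.
\end{theorem}

\begin{remark}
We quote Theorem \ref{thTr} for characteristic zero; what is new is the case of
characteristic $p>0$.
The proof in \cite{Tr1} rests on Blichfeldt's list of finite linear groups, on
the Chevalley-Shephard-Todd theorem and on resolving tame quotient
singularities. These tools fail in characteristic $p$.
There are infinite families of primitive groups, such as $PSL_3(\bF_q)$ and
$PSU_3(\bF_q)$, and representations need not be semisimple.
Over an imperfect field, even the unique fixed point of a group need not be
$k$-rational.
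\end{remark}

In place of a list of groups we use the following criterion.

\begin{theorem}\label{thSylow}
Let $k$ be a finite field and $G$ be a finite group of $k$-automorphisms of
$k(x,y)$. If $k(x,y)^P$ is $k$-rational for every Sylow subgroup $P$ of $G$,
then $k(x,y)^G$ is $k$-rational.
\end{theorem}

The main theorem gives the answer to the linear Noether problem in dimension
three, together with two further consequences.

\begin{corollary}\label{cor}
Let $k$ be any field and $G$ be a finite group.\\
{\rm (1)} If $G\leq GL_3(k)$, then $k(x_1,x_2,x_3)^G$ is $k$-rational.\\
{\rm (2)} If $G\leq GL_3(k)$, then $k(G)$ is stably $k$-rational. If moreover
$k$ is infinite, then $G$ has a generic polynomial over $k$ with three
parameters.\\
{\rm (3)} If $G\leq\Aut_k k[x,y]$, then $k(x,y)^G$ is $k$-rational.
\end{corollary}

Thus three is the largest dimension in which the linear Noether problem has an
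affirmative answer for all groups and all fields.

Section \ref{sePre} collects the tools and contains the proof of
Theorem \ref{thSylow}.
In Section \ref{seProof} we prove Theorem \ref{thmain}, distinguishing cases
according to the algebra spanned by the group, and then deduce
Corollary \ref{cor}.

\section{Preliminaries}\label{sePre}

\subsection{Two rationality results}

\begin{lemma}[{Ahmad, Hajja and Kang \cite[Theorem 3.1]{AHK}, see also Miyata \cite{Miy}}]\label{lAHK}
Let $L$ be a field and $G$ be a finite group acting on $L(x)$.
Suppose that $\sigma(L)=L$ and $\sigma(x)=a_\sigma x+b_\sigma$ with
$a_\sigma,b_\sigma\in L$ for every $\sigma\in G$.
Then $L(x)^G=L^G(f)$ for some $f\in L[x]$.
\end{lemma}

\begin{theorem}[{Voskresenskii \cite[Theorem 2]{Vo}}]\label{thVo}
Every two-dimensional algebraic torus over a field $k$ is $k$-rational.
\end{theorem}

\subsection{A rationality criterion for surfaces over finite fields}

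In this subsection $k$ is finite and surfaces are smooth and projective.
For a surface $Y$ we put $\overline{Y}=Y\otimes_k\overline{k}$.

\begin{theorem}[{Manin \cite[Chapter IV]{Ma}, Iskovskikh \cite[Theorem 1]{Is1}, \cite[Section 4]{Is2}}]\label{thMI}
Let $Y$ be a geometrically rational surface over a finite field $k$.\\
{\rm (1)} The group $H^1(k,\Pic\overline{Y})$ is a $k$-birational invariant.\\
{\rm (2)} $Y$ is $k$-birational to a surface $Y'$ which is either a del Pezzo
surface of Picard number $1$ over $k$, or a conic bundle over $\bP^1_k$ of Picard
number $2$ over $k$.\\
{\rm (3)} $Y'$ has a $k$-point, and $Y'$ is $k$-rational if $K_{Y'}^2\geq 5$.
\end{theorem}

\begin{theorem}[{Colliot-Th\'el\`ene \cite[Th\'eor\`eme 4.1]{CT}}]\label{thCT}
Let $Y$ be a geometrically rational surface over a finite field $k$.
If $H^1(k',\Pic\overline{Y})=0$ for every finite extension $k'/k$, then $Y$ is
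$k$-rational.
\end{theorem}

The original proof is a case-by-case analysis, and \cite{CT} asks for an argument
avoiding it, especially for del Pezzo surfaces of degree at most $3$.
The proof below uses only the characteristic polynomial of Frobenius. It needs no
list of conjugacy classes in Weyl groups.

\begin{proof}
We may assume that $Y=Y'$ is as in Theorem \ref{thMI}, and we have to show that
$K_Y^2\geq 5$.
The Frobenius acts on the unimodular lattice $\Lambda=\Pic\overline{Y}$ by an
isometry $\varphi$ of finite order. By hypothesis $H^1(C,\Lambda)=0$ for every
subgroup $C$ of $\langle\varphi\rangle$.

Write the characteristic polynomial of $\varphi$ as $(t-1)^rf(t)$ with
$f(1)\neq 0$. We recall the Artin-Tate formula (cf. Milne \cite{Mil}), valid for
every geometrically rational surface:
\begin{equation}\label{eqAT}
|H^1(\langle\varphi\rangle,\Lambda)|=f(1)/|\disc\Lambda^\varphi|.
\end{equation}
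Indeed, let $\Lambda_0$ be the orthogonal complement of $\Lambda^\varphi$. Then
$H^1=\Lambda_0/(1-\varphi)\Lambda$, and
\begin{align*}
[\Lambda_0:(1-\varphi)\Lambda_0]&=f(1),\\
[(1-\varphi)\Lambda:(1-\varphi)\Lambda_0]
&=[\Lambda:\Lambda^\varphi\oplus\Lambda_0]=|\disc\Lambda^\varphi|.
\end{align*}

\medskip
\noindent
\textbf{Case 1:} $Y$ is a conic bundle.
Since the Picard number is $2$, all singular fibers are irreducible over $k$.
Suppose that they lie over closed points of degrees $d_1,\ldots,d_s$.
Then $K_Y^2=8-\sum d_i$ and $f=\prod_i(t^{d_i}+1)$.
The lattice $\Lambda^\varphi$ contains $K_Y$ and the class of a fiber, which span
a sublattice of finite index and of discriminant $-4$.
Hence \eqref{eqAT} gives $1\geq 2^s/4$, that is, $s\leq 2$.

The same bound holds for the number of irreducible singular fibers over any
finite extension $k'$, because we may first contract one component of each
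reducible fiber.
If $[k':k]=d_i$, the $i$-th point gives rise to $d_i$ such fibers.
Thus $d_i\leq 2$, and $d_1=d_2=2$ is impossible. We get $K_Y^2\geq 5$.

\medskip
\noindent
\textbf{Case 2:} $Y$ is a del Pezzo surface of degree $d$.
Suppose that $d\leq 4$. Since $\overline{Y}$ contains a $(-1)$-curve, $K_Y$ is
primitive and $\Lambda^\varphi=\bZ K_Y$. By \eqref{eqAT},
\[
\deg f=9-d,\qquad f(1)=d.
\]
Here $f$ is a product of cyclotomic polynomials $\Phi_n$ with $n\geq 2$.
Recall that $\Phi_n(1)=\ell$ if $n$ is a power of a prime $\ell$, and
$\Phi_n(1)=1$ otherwise.

Fix a prime $\ell$, and let $\psi$ be the $\ell$-part of $\varphi$.
Let $m_j$ be the multiplicity of a primitive $\ell^j$-th root of unity as an
eigenvalue of $\psi$.
The factor $t-1$ contributes $1$ to $m_0$. A factor $\Phi_{\ell^jn'}$ of $f$ with
$\ell\nmid n'$ contributes $\phi(n')$ to $m_j$, where $\phi$ is Euler's function.
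We claim that
\begin{equation}\label{eqHer}
\ell^{j-1}m_j\leq\sum_{i<j}\phi(\ell^i)\,m_i\qquad (j\geq 1).
\end{equation}
We may assume $m_j>0$. Then $\psi^{\ell^{j-1}}$ generates a group $C$ of order
$\ell$ acting on the lattice $\Lambda'$ of vectors fixed by $\psi^{\ell^j}$.
Inflation is injective on $H^1$, so $H^1(C,\Lambda')=0$.
Let $b$ and $a$ be the left and right sides of \eqref{eqHer}. Then
$\Lambda'\otimes\bQ\simeq\bQ^a\oplus\bQ(\zeta_\ell)^b$, so the Herbrand quotient
of $\Lambda'$ is $\ell^{a-b}$. It is at least $1$, which proves the claim.

As $\sum_{i<j}\phi(\ell^i)=\ell^{j-1}$, inequality \eqref{eqHer} bounds $m_j$ by
a weighted mean of $m_0,\ldots,m_{j-1}$. Therefore:

\smallskip
$(*)$ $m_1\leq m_0$; and if $m_0=1$, then $(m_j)_{j\geq 0}$ has the form
$(1,\ldots,1,0,0,\ldots)$.

\smallskip
Let $d\in\{1,2,4\}$. A factor $\Phi_n$ of $f$ with $n$ odd forces $f=\Phi_{15}$.
For $\ell=3$ we would get $(m_0,m_1)=(1,4)$, contrary to $(*)$.
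So all $n$ are even, and $m_0=1$ for $\ell=2$.
By $(*)$ we have $f=\Phi_2\Phi_4\cdots\Phi_{2^s}$ for some $s$.
Then $d=2^s$ and $9-d=2^s-1$, which gives $d=5$, a contradiction.

Let $d=3$. Then $f$ is one of $\Phi_9$, $\Phi_3\Phi_6^2$, $\Phi_3\Phi_{12}$,
$\Phi_3\Phi_{10}$.
For the first three, $\ell=3$ gives $(m_0,m_1,m_2)=(1,0,1)$, $(1,3,0)$,
$(1,3,0)$ respectively. For the last, $\ell=2$ gives $(m_0,m_1)=(3,4)$.
Each of these contradicts $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thSylow}]
We use the standard transfer argument, and may assume $G\neq\{1\}$.
By resolution of singularities of surfaces, $k(x,y)^G$ has a smooth projective
model $Y$. It is geometrically rational by Theorem \ref{thCZ}.
For a Sylow subgroup $P$, choose a smooth projective model $Y_P$ of $k(x,y)^P$
such that the induced map $\pi:Y_P\to Y$ is a morphism. The composite
\[
\Pic\overline{Y}\xrightarrow{\ \pi^*\ }\Pic\overline{Y}_P
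\xrightarrow{\ \pi_*\ }\Pic\overline{Y}
\]
of Galois-equivariant maps is multiplication by $[G:P]$.
Let $k'/k$ be finite. Since $Y_P$ is $k$-rational,
$H^1(k',\Pic\overline{Y}_P)=0$. Hence $[G:P]$ annihilates
$H^1(k',\Pic\overline{Y})$.
These indices have greatest common divisor $1$, so Theorem \ref{thCT} applies.
\end{proof}

\subsection{Finite linear groups in positive characteristic}

In this subsection ${\rm char}\,k=p>0$. The first lemma is classical.

\begin{lemma}\label{lDescent}
Let $A$ be a central simple $k$-algebra of degree $n$ and $\Gamma\leq A^\times$
be a finite group which spans $A$.
Then there are a finite subfield $k_1\subset k$ and an isomorphism
$A\simeq M_n(k)$ which carries $\Gamma$ into $GL_n(k_1)$.
\end{lemma}

\begin{proof}
The reduced traces of the elements of $\Gamma$ are sums of roots of unity, so
they generate a finite field $k_1\subset k$.
Choose a basis of $A$ contained in $\Gamma$.
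Since the trace form is non-degenerate, every element of $\Gamma$ has its
coordinates in $k_1$.
Thus the $k_1$-span $A_1$ of $\Gamma$ satisfies $A_1\otimes_{k_1}k=A$.
It is central simple, so $A_1\simeq M_n(k_1)$ by Wedderburn's theorem.
\end{proof}

\begin{theorem}[{Dickson, see Suzuki \cite[Chapter 3, Theorem 6.17]{Su}}]\label{thDickson}
Let $\Gamma$ be a finite subgroup of $SL_2(\overline{k})$ whose Sylow
$p$-subgroups are not normal.
If $p$ is odd, then $\Gamma$ contains a subgroup isomorphic to $SL_2(\bF_p)$ or
$SL_2(\bF_5)$.
If $p=2$, then $\Gamma$ is dihedral of order $2m$ with $m>1$ odd, or is
isomorphic to $SL_2(\bF_q)$ with $q=2^r\geq 4$.
\end{theorem}

\begin{lemma}\label{lH1}
Let $W=k^2$ and let $G\leq GL(W)$ be a finite irreducible group with
$H^1(G,W)\neq 0$. Then $G$ spans $\End W$ and $\dim_k H^1(G,W)=1$.
\end{lemma}

\begin{proof}
The span of $G$ is a quadratic field or $\End W$.
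The hypothesis implies that $p$ divides $|G|$, and a field of characteristic $p$
has no multiplicative element of order $p$. So $G$ spans $\End W$.

The index of $G^+=G\cap SL(W)$ in $G$ is prime to $p$, so $H^1(G,W)$ embeds into
$H^1(G^+,W)$.
A normal Sylow $p$-subgroup of $G^+$ would be normal in $G$, and its line of
fixed vectors would be $G$-stable. Hence Theorem \ref{thDickson} applies to
$G^+$.
If $p$ is odd, then $G^+$ has even order and so contains $-1$. This forces
$H^1(G^+,W)=0$. Thus $p=2$.

Now $G^+$ is generated by a dihedral subgroup $\Delta$ of order $2m$, with $m>1$
odd, and an involution $\tau$.
(In $SL_2(\bF_q)$, take the monomial matrices and
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.)
The normal subgroup of order $m$ of $\Delta$ lies in $SL(W)$, so it fixes no
non-zero vector. Hence $H^1(\Delta,W)=0$.
Every class in $H^1(G^+,W)$ is therefore represented by a cocycle $c$ vanishing
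on $\Delta$.
Such a cocycle is determined by $c(\tau)$, which lies on the line
${\rm Ker}(1+\tau)$.
\end{proof}

\subsection{Severi-Brauer surfaces and cubic subalgebras}\label{ssSB}

We refer to Gille and Szamuely \cite[Chapter 5]{GS} for the following facts.
A Severi-Brauer surface $S$ corresponds to a central simple $k$-algebra $A$ of
degree $3$, and $\Aut_k(S)=A^\times/k^\times$.
Either $A=\End V$ and $S=\bP(V)$ is the plane of lines in $V$, or $A$ is a
division algebra. In the latter case $k$ is infinite and $S(k)=\emptyset$.

Let $L\subset A$ be a commutative subalgebra of dimension $3$ which is a field or
an \'etale algebra. It is its own centralizer in $A$. Put
\[
T_L=R_{L/k}(\bG_m)/\bG_m .
\]
This is a smooth connected commutative group of dimension $2$, and it is a torus
if $L$ is \'etale.
Over a separable closure $k_s$ we have $A\otimes k_s=\End V$, where $V$ is free
of rank one over $L\otimes k_s$.
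The generators of this module form a Galois-stable open subset of $\bP(V)$. It
descends to an open subset $U_L\subset S$, which is a $T_L$-torsor.
The normalizer of $L$ in $A^\times$ preserves $U_L$.
Moreover, $U_L$ has a $k$-point if and only if $S\simeq\bP^2_k$.

\section{Proof of Theorem \ref{thmain}}\label{seProof}

By Theorem \ref{thTr} we may assume that ${\rm char}\,k=p>0$.
We treat (1) and (2) together. Let $S$ be any Severi-Brauer surface, with algebra
$A$, and let $G\leq A^\times/k^\times$ be finite.
The assertions are clear for $G=\{1\}$, so let $G\neq\{1\}$.
Let $\tG\leq A^\times$ be the preimage of $G$ and $B\subset A$ be its $k$-span.

If $A=\End V$ and $V$ is reducible, then $G$ fixes a $k$-point
(Section \ref{ssPoint}) or preserves a $k$-line (Section \ref{ssLine}).
In all other cases $B$ is a cubic field (Section \ref{ssField}) or $B=A$
(Section \ref{ssFull}).
For a division algebra $A$ this is clear. For irreducible $V$ it follows from the
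density theorem, because $\End_B V$ has degree $1$ or $3$ over $k$.
Sections \ref{ssImp} and \ref{ssFinite} treat two special situations to which the
last two of these sections will be reduced.

\subsection{The case where $G$ fixes a $k$-point}\label{ssPoint}

Here $S=\bP^2_k$. Choose coordinates so that the fixed point is $X_1=X_2=0$.
Then $G$ preserves $F=k(X_1/X_2)$ and sends $x=X_0/X_2$ to elements of $Fx+F$.
By Lemma \ref{lAHK} and L\"uroth's theorem, $S/G$ is $k$-rational.

\subsection{The case where $B$ is a cubic field}\label{ssField}

Put $T=T_B$ and $U=U_B$. Then $G\leq T(k)$, and $U/G$ is a torsor under $T/G$.

\medskip
\noindent
\textbf{Case 1:} $B/k$ is separable.
Then $T/G$ is a two-dimensional torus.
By Theorem \ref{thVo}, $S/G$ is $k$-rational as soon as $U/G$ has a $k$-point.
This holds if $S\simeq\bP^2_k$.
Suppose that $A$ is a division algebra. The class $[U]\in H^1(k,T)$ is non-zero
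and is split by $B$, so it has order $3$.

\smallskip
(i) Suppose that $3$ divides $|G|$.
Take $g\in\tG\setminus k^\times$ with $g^3\in k$. Then $B=k(g)$ and $p\neq 3$.
Let $k'=k(\omega)$, where $\omega$ is a primitive cube root of unity.
By the Skolem-Noether theorem there is $h\in(A\otimes k')^\times$ with
$hgh^{-1}=\omega g$.
In a basis of eigenvectors of $g$, the element $h$ is a monomial matrix which
permutes the coordinate axes cyclically.
Its three eigenlines have no vanishing coordinate, so they lie in $U$. They form
one orbit of $g$, and this orbit is Galois-stable over $k'$.
Its image is a $k'$-point of $U/G$.
Thus the class of $U/G$ in $H^1(k,T/G)$ is killed by $[k':k]\leq 2$ as well as by
$3$. It vanishes, and $S/G$ is $k$-rational.

\smallskip
(ii) Suppose that $3$ does not divide $|G|$.
Multiplication by $|G|$ on $T$ factors through $T/G$, and $|G|\cdot[U]\neq 0$.
Hence $U/G$ has no $k$-point. Since $k$ is infinite, $S/G$ is not
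$k$-unirational.

\medskip
\noindent
\textbf{Case 2:} $B/k$ is inseparable.
Then $p=3$. Take $g\in\tG\setminus k^\times$. We have $B=k(g)$ and $g^3=a\in k$.
In particular $3$ divides $|G|$, and we must show that $S/G$ is $k$-rational.

Let $D$ be the $k$-derivation of $B$ with $D(g)=g$. It satisfies $D^3=D$ and
${\rm Ker}\,D=k$. The formula
\[
y:=D(x)/x=y_0+y_1g+y_2g^2
\]
defines homomorphisms $y_0,y_1,y_2:T\to\bG_a$. Both $y_1$ and $y_2$ vanish at
$g$.

Let $F=k(T)$, and let $x\in B\otimes F$ represent the generic point.
Since $(D-y)(xz)=xD(z)$, the kernel of $D-y$ on $B\otimes F$ is the line $Fx$.
This line is therefore defined over $k(y_0,y_1,y_2)$, which means that
$F=k(y_0,y_1,y_2)$.
In characteristic $3$ we have $D^3(x)=(D^2(y)+y^3)x$. So $D^3=D$ gives
$y=D^2(y)+y^3$, that is,
\[
y_0=y_0^3+ay_1^3+a^2y_2^3 .
\]
Thus $[F:k(y_1,y_2)]\leq 3$. As $g$ acts on $F$ with order $3$, we obtain
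$F^{\langle g\rangle}=k(y_1,y_2)$.

The homomorphism $(y_1,y_2):T/\langle g\rangle\to\bG_a^2$ is birational, hence an
isomorphism.
Since $H^1(k,\bG_a)=0$, the torsor $U/\langle g\rangle$ is isomorphic to
$\bA^2_k$, and $G$ acts on it by translations.
Translations fix the points at infinity, so $S/G$ is $k$-rational by
Section \ref{ssPoint}.

\subsection{The imprimitive case}\label{ssImp}

We call $G$ {\it imprimitive} if $\tG$ normalizes a cubic \'etale subalgebra
$L\subset A$ and induces on $L$ a group of automorphisms of order $3$.
Then $3$ divides $|G|$. We show that $S/G$ is $k$-rational.

\medskip
\noindent
\textbf{Step 1.} {\it The quotient of any Severi-Brauer surface by a group of
order $3$ is $k$-rational.}

Let $g\in A^\times\setminus k^\times$ lift a generator, with $g^3=a\in k$.
If $a$ is not a cube, then $k[g]$ is a cubic field and Section \ref{ssField}
applies.
Otherwise we may assume $g^3=1$.
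A cube root of unity cannot generate a cubic field, so $A$ is not a division
algebra.
The irreducible factors of $t^3-1$ have degree at most $2$, so the characteristic
polynomial of $g$ has a root in $k$. Now Section \ref{ssPoint} applies.

\medskip
\noindent
\textbf{Step 2.} {\it Reduction to Step 1.}

We use the description of twisted monomial actions of order $3$ by
Severi-Brauer surfaces (see Roquette \cite{Ro}, and Hoshi and Kitayama
\cite[Section 2.3]{HK}).
The kernel of the action of $G$ on $L$ is $N=G\cap T_L(k)$, and
$G/N=\langle\rho\rangle$ has order $3$.
The quotient $U'=U_L/N$ is a torsor under the torus $T'=T_L/N$, and $\rho$ acts
compatibly on $U'$ and $T'$.

The element $\rho$ permutes the three primitive idempotents of $L\otimes k_s$
cyclically. The Galois action on them commutes with $\rho$, so it is given by
powers of $\rho$.
The same is then true on the cocharacter lattice $\Lambda'$ of $T'$, which is
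commensurable with that of $T_L$.
As a $\bZ[\rho]$-module, $\Lambda'$ is torsion-free of rank one over the
principal ideal domain $\bZ[\zeta_3]$. Choose a generator $v$.

The rays spanned by $v,\rho v,\rho^2v$ form the fan of $\bP^2$, and this fan is
stable under $\rho$ and under the Galois group.
Hence both actions extend from $U'\otimes k_s$ to $\bP^2_{k_s}$.
By Galois descent, $U'$ is an open subset of a Severi-Brauer surface $S'$ on
which $\rho$ acts biregularly.
Then $k(S)^G=k(S')^{\langle\rho\rangle}$ is $k$-rational by Step 1.

\subsection{The case where $G$ is defined over a finite field}\label{ssFinite}

Suppose that $S=\bP^2_k$ and that $G$ is conjugate to a subgroup of $PGL_3(k_1)$
for a finite field $k_1\subset k$.
Rationality is preserved by extension of the base field, so we may assume that
$k=\bF_q$.
By Theorem \ref{thSylow} we may also assume that $G$ is an $\ell$-group for a
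prime $\ell$. We have
\[
|\bP^2(\bF_q)|=q^2+q+1,\qquad
|PGL_3(\bF_q)|=q^3(q-1)^2(q+1)(q^2+q+1).
\]

\medskip
\noindent
\textbf{Case 1:} $\ell\nmid q^2+q+1$.
Then $G$ fixes a $k$-point, and Section \ref{ssPoint} applies.

\medskip
\noindent
\textbf{Case 2:} $\ell\mid q^2+q+1$ and $\ell\neq 3$.
Then $\ell\nmid q(q-1)(q+1)$. So the subgroup $\bF_{q^3}^\times/\bF_q^\times$,
of order $q^2+q+1$, contains a conjugate of $G$.
Section \ref{ssField} applies.

\medskip
\noindent
\textbf{Case 3:} $\ell=3$ divides $q^2+q+1$.
Then $q\equiv 1\pmod 3$ and $q^2+q+1\equiv 3\pmod 9$.
The monomial matrices with even underlying permutation give a subgroup of order
$3(q-1)^2$. Its index is prime to $3$, so it contains a conjugate of $G$.
Thus $G$ is diagonal or imprimitive, and Section \ref{ssPoint} or
Section \ref{ssImp} applies.

\medskip
In every case $S/G$ is $k$-rational.

\subsection{The case where $G$ preserves a $k$-line}\label{ssLine}

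Here $S=\bP^2_k$, and $G$ acts on the complement $W=k^2$ of the line by affine
transformations.
Let $\overline{G}\leq GL(W)$ be the group of linear parts and $N\leq W$ be the
subgroup of translations in $G$, of order $p^r$.
If $\overline{G}$ is reducible, then $G$ fixes a $k$-point at infinity.
So we assume that $\overline{G}$ is irreducible.

\medskip
\noindent
\textbf{Step 1.} {\it Reduction to the case $N=0$.}

For $i\geq 0$, let $\overline{G}^{(i)}$ be the group obtained by raising all
matrix entries to the $p^i$-th power.
The span of $\overline{G}$ is $M_2(k)$ or a quadratic field. In the second case
this field is generated by roots of unity, so it is separable.
Hence $\overline{G}$ remains irreducible over $k^{1/p^i}$. Equivalently,
$\overline{G}^{(i)}$ is irreducible over $k$.

Let $x,y$ be the coordinates on $W$. Put $\cA_{-1}=0$ and
\[
\cA_i=\bigoplus_{0\leq j\leq i}\bigl(k\,x^{p^j}\oplus k\,y^{p^j}\bigr).
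\]
The group $\overline{G}$ acts on $\cA_i$, and $\cA_i/\cA_{i-1}$ is irreducible
by the previous paragraph.
Let $\cA_i^N\subset\cA_i$ be the subspace of polynomials vanishing on $N$.
It is $\overline{G}$-stable. Its elements are additive, so it has codimension at
most $r$.

Take the least $i$ with $\cA_i^N\neq 0$. Then $2i=\dim\cA_{i-1}\leq r$.
The injection $\cA_i^N\to\cA_i/\cA_{i-1}$ is bijective by irreducibility.
So $\cA_i^N$ has a basis
\[
f_1\in x^{p^i}+\cA_{i-1},\qquad f_2\in y^{p^i}+\cA_{i-1}.
\]
The monomials $x^ay^b$ with $a,b<p^i$ generate $k[x,y]$ as a module over
$k[f_1,f_2]$. Therefore
\[
[k(x,y):k(f_1,f_2)]\leq p^{2i}\leq|N|.
\]
Since $f_1$ and $f_2$ are $N$-invariant, it follows that $k(x,y)^N=k(f_1,f_2)$.

For $g\in G$, written as $g(w)=\overline{g}w+c$, we have
$f_j(g(w))=f_j(\overline{g}w)+f_j(c)$.
Thus $G/N$ acts affinely on the coordinates $f_1,f_2$, and its linear parts form
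the irreducible group $\overline{G}^{(i)}\simeq G/N$.
We may therefore assume that $N=0$.

\medskip
\noindent
\textbf{Step 2.} {\it The case $N=0$.}

Now $G\simeq\overline{G}$ acts by $g(w)=\overline{g}w+c(g)$ for a cocycle
$c:G\to W$.
If $c$ is a coboundary, then $G$ fixes a $k$-point.
Otherwise Lemma \ref{lH1} and Lemma \ref{lDescent} allow us to assume that
$\overline{G}\leq GL_2(k_1)$ for a finite field $k_1\subset k$, and that
\[
H^1(G,W)=H^1(G,k_1^2)\otimes_{k_1}k
\]
is one-dimensional.
So $c$ is cohomologous to $\lambda c_1$, where $\lambda\in k^\times$ and $c_1$ is
a cocycle with values in $k_1^2$.
After conjugation by a translation and a homothety, we have $c=c_1$.
Then $G\leq PGL_3(k_1)$, and $S/G$ is $k$-rational by Section \ref{ssFinite}.

\subsection{The case of $B=A$}\label{ssFull}

Let $k_0$ be the algebraic closure of $\bF_p$ in $k$. Let $G_0$ be the kernel of
the homomorphism
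\[
G\longrightarrow k^\times/k_0^\times(k^\times)^3
\]
induced by the reduced norm.
Thus $G_0$ consists of the elements having a lift with reduced norm in $k_0$, and
$G/G_0$ is an elementary abelian $3$-group.

Let $g\in\tG$ with $\Trd(g)\neq 0$.
Some power of $g$ is a scalar, so the ratios of its eigenvalues are roots of
unity. Hence
\[
\Nrd\bigl(g/\Trd(g)\bigr)=\Nrd(g)/\Trd(g)^3\in k_0 ,
\]
and the class of $g$ lies in $G_0$.
In other words, {\it every lift of an element outside $G_0$ has reduced trace
zero}.

For $\gamma\in G/G_0$, let $A_\gamma$ be the span of the elements of $\tG$ lying
over $\gamma$.
Then $A=\sum_\gamma A_\gamma$, and $\Trd(A_\gamma A_{\gamma'})=0$ unless
$\gamma\gamma'=1$.
The trace form of $A$ is non-degenerate. So the sum is direct, and the trace form
is non-degenerate on the subalgebra $A_1$.
Each $A_\gamma$ equals $A_1g$ for some $g\in\tG$. Therefore
\[
[G:G_0]\cdot\dim_k A_1=9 .
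\]

\medskip
\noindent
\textbf{Case 1:} $G=G_0$.
Lift each element of $G$ to an element of $\tG$ with reduced norm in $k_0$, and
let $\Gamma$ be the group generated by these lifts.
The reduced norms of the elements of $\Gamma$ lie in a finite field.
Hence $\Gamma\cap k^\times$ is finite, and so is $\Gamma$.
Since $\Gamma$ spans $A$, Lemma \ref{lDescent} shows that $S\simeq\bP^2_k$ and
that $G$ is defined over a finite field. Section \ref{ssFinite} applies.

\medskip
\noindent
\textbf{Case 2:} $[G:G_0]=3$.
The radical of $A_1\otimes\overline{k}$ lies in the kernel of the trace form, so
it is zero. Being semisimple of dimension $3$, the algebra
$A_1\otimes\overline{k}$ is isomorphic to $\overline{k}^{\,3}$.
Thus $A_1$ is a cubic \'etale algebra.
It is normalized by $\tG$ and centralized by the lifts of $G_0$. It is not
centralized by $\tG$, because $\tG$ spans $A$.
So $G$ is imprimitive, and Section \ref{ssImp} applies.

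\medskip
\noindent
\textbf{Case 3:} $[G:G_0]=9$.
Then $A_1=k$, $G_0=\{1\}$ and $G\simeq C_3\times C_3$.
The trace form is non-degenerate on $A_1$, so $\Trd(1)=3\neq 0$ in $k$.
Take $g\in\tG\setminus k^\times$.
The elements $1,g,g^2$ lie in different summands $A_\gamma$, and
$g^3\in k^\times$. Hence $L=k[g]$ is a cubic \'etale algebra.
It is normalized by $\tG$, since $G$ is abelian, and it is not centralized by
$\tG$.
So $G$ is again imprimitive, and Section \ref{ssImp} applies.

\medskip
In all three cases $S/G$ is $k$-rational, and either $S\simeq\bP^2_k$ or $3$
divides $|G|$. This completes the proof of Theorem \ref{thmain}.\qed

\bigskip
\noindent
{\it Proof of Corollary \ref{cor}.}
(1) Put $F=k(x_1/x_3,x_2/x_3)$. The group $G$ preserves $F$ and multiplies $x_3$
by elements of $F^\times$.
By Lemma \ref{lAHK}, $k(x_1,x_2,x_3)^G$ is rational over $F^G$.
The field $F^G$ is $k$-rational by Theorem \ref{thmain} (1).

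(2) By the no-name lemma (see \cite[Section 1]{Le}), the fixed fields of any two
faithful representations are stably isomorphic. So $k(G)$ is stably $k$-rational
by (1).
Over an infinite field, a faithful $n$-dimensional representation with
$k$-rational fixed field yields a generic polynomial with $n$ parameters (Kemper
and Mattig \cite[Theorem 7]{KeMa}).

(3) The group $\Aut_k k[x,y]$ is the amalgamated product of its affine and
triangular subgroups (van der Kulk \cite{vdK}).
A finite subgroup of an amalgamated product is conjugate into one of the factors
(Serre \cite[I.4.3]{Se}).
If $G$ is affine, we apply Theorem \ref{thmain} (1).
If $G$ is triangular, we apply Lemma \ref{lAHK} and L\"uroth's theorem.\qed

\end{document}
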